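# Classification of q-Araki–Woods factors with essential spectrum, and of their embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<|q|<1$, and let $U$ be an orthogonal representation of $\mathbb R$ whose generator has nonempty essential spectrum. This includes every representation that is not almost periodic. We prove that the $q$-Araki–Woods factor of $U$ remembers both $q$ and $U$. More generally, every embedding with expectation of this factor into a finite amplification of an $r$-Araki–Woods algebra is a direct sum of second quantizations. In particular, the $q$-Gaussian factor with infinitely many generators has trivial fundamental group and outer automorphism group $O(\ell^2)$.

## 1. Introduction

Let $U$ be a strongly continuous orthogonal representation of $\mathbb R$ on a separable real Hilbert space $H$, and let $|q|<1$. Hiai [Hi] associated with these data a von Neumann algebra $\Gamma_q(H,U)$. For $q=0$ it is Shlyakhtenko's free Araki–Woods algebra [S]. For trivial $U$ it is the $q$-Gaussian algebra $\Gamma_q(H)$ of [BS, BKS]. We address the problem of classifying these algebras in terms of $q$ and $U$.

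### Previous results

For $q=0$, the almost periodic factors were classified by Shlyakhtenko [S], and a family of non-almost-periodic ones by Houdayer, Shlyakhtenko and Vaes [HSV]. For $\dim H<\infty$ and small $|q|$, one has $\Gamma_q(H,U)\cong\Gamma_0(H,U)$, by Guionnet–Shlyakhtenko [GS] and Nelson [N]. Factoriality in general is due to Kumar, Skalski and Wasilewski [KSW]. The strongest non-isomorphism results for $q\ne0$ are the following.

- Caspers [C], building on [BCKW], proved $\Gamma_q(\ell^2)\not\cong\Gamma_0(\ell^2)$. Ding and Peterson [DP] separated $\Gamma_q(\ell^2)$ from the $q$-Gaussian algebras with finitely many generators.
- Ding and Tan [DT] separated a broad class of infinitely generated $q$-Araki–Woods factors from the free ones and from those with $\dim H<\infty$.
- Ding and Yang [DY] proved that $\Gamma_q(\ell^2)\cong\Gamma_r(\ell^2)$ forces $q=r$.
- Isono [I] computed Connes' $\tau$-invariant and constructed a continuum of non-isomorphic $q$-Araki–Woods factors with the same $\tau$-invariant. He also showed that nontrivial Bogoliubov automorphisms are outer.

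### New results

Call $(H,U)$ **large** if the generator of $U$ has an infinite-dimensional spectral subspace for some bounded interval. Every representation that is not almost periodic is large, and so is the trivial representation on $\ell^2$. An intertwining isometry $T:(H,U)\to(K,V)$ induces an embedding $\Gamma(T):\Gamma_q(H,U)\to\Gamma_q(K,V)$, its second quantization.

In Theorems A and B,
$$N=\Gamma_q(H,U),\quad 0<|q|<1,\ (H,U)\text{ large};\qquad M=\Gamma_r(K,V),\quad |r|<1,\ (K,V)\text{ arbitrary}.$$

**Theorem A.** *We have $N\cong M$ if and only if $q=r$ and $U$ is orthogonally equivalent to $V$. Every automorphism of $N$ has the form $\operatorname{Ad}u\circ\Gamma(T)$ for a unique $T$ in the group $O(H,U)$ of orthogonal operators commuting with $U$. Hence $\operatorname{Out}(N)\cong O(H,U)$.*

An inclusion is *with expectation* if it admits a faithful normal conditional expectation.

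**Theorem B.** *Let $\theta:N\to \mathbb M_\nu(M)$ be an injective normal $*$-homomorphism, and put $p=\theta(1)$. Suppose that $\theta(N)\subset p\mathbb M_\nu(M)p$ is with expectation. Then $r=q$, and*
$$\theta(a)=\sum_{i\in I}u_i\,\Gamma(T_i)(a)\,u_i^*\qquad(a\in N).$$
*Here $I$ is finite or countable, the $T_i:(H,U)\to(K,V)$ are intertwining isometries, and the $u_i\in\mathbb M_{\nu,1}(M)$ satisfy $u_i^*u_j=\delta_{ij}$. The family $(T_i)$ is unique up to permutation.*

**Corollary C.** *Let $N=\Gamma_q(\ell^2)$ with $0<|q|<1$.*

1. *For $\dim K\geq2$ and $t>0$, the factor $N$ embeds unitally in $\Gamma_r(K)^t$ if and only if $r=q$, $\dim K=\infty$ and $t\in\mathbb N$.*
2. *The fundamental group of $N$ is trivial, and $\operatorname{Out}(N)\cong O(\ell^2)$.*
3. *The finite Jones indices of subfactors of $N$ are exactly the positive integers.*

Theorem A is false for $q=0$ by [S], and for finite-dimensional $H$ and small $|q|$ by [N, S]. We do not settle the case in which both representations are almost periodic, with finite multiplicities and no finite accumulation point of eigenvalues.

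### Method

The key idea of [C] is that generators escaping to infinity in $H$ violate the W\*-version of the Akemann–Ostrand property. We apply this idea to their images under $\theta$, and conclude that these images keep a component of bounded tensor degree. From the lowest such component we construct a self-adjoint operator $\Phi$. We then show that $\Phi$ is an exponentiated number operator for $\theta(N)$ and for $M'$ simultaneously, and this determines $\theta$. The preprints [DP, DT, DY, I] are cited only for context and credit.

## 2. Preliminaries

Inner products are linear in the second variable. The facts below on Fock spaces and second quantization are standard [BS, S, Hi].

We realize $H$ as a closed real subspace of a complex Hilbert space $\mathcal H$, with $H\cap iH=0$ and $H+iH$ dense. Its inner product is $\operatorname{Re}\langle\cdot,\cdot\rangle$. If $S=J\Delta^{1/2}$ is the closed antilinear involution fixing $H$, then $U_t=\Delta^{-it}|_H$. The subspace
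$$H'=\{\eta:\langle\xi,\eta\rangle\in\mathbb R\text{ for all }\xi\in H\}$$
is of the same kind. Its involution is $S^*$, and $H''=H$.

Let $\mathcal F=\mathcal F_q(\mathcal H)$ be the $q$-Fock space, with vacuum $\Omega$. Let $\Pi_j$ be the projection onto degree $j$, and put $Q_t=\sum_jt^j\Pi_j$. The left and right creation operators satisfy
$$L(\xi)^*L(\eta)-qL(\eta)L(\xi)^*=\langle\xi,\eta\rangle,\qquad\text{and likewise for }R,\tag{1}$$
$$[L(\xi),R(\eta)]=0,\qquad [L(\xi)^*,R(\eta)]=\langle\xi,\eta\rangle Q_q.\tag{2}$$
For orthonormal vectors $e_i$,
$$\sum_iL(e_i)L(e_i)^*\le(1-|q|)^{-1},\qquad\text{and likewise for }R.\tag{3}$$
If $\xi_n\to0$ weakly, then $L(\xi_n)^*\to0$ and $R(\xi_n)^*\to0$ strongly. The common kernel of the $L(\xi)^*$ is $\mathbb C\Omega$, so the $L(\xi)$ and their adjoints act irreducibly. The same holds for $R$.

For $\zeta$ of degree $k$, put $L(\zeta)w=\zeta\otimes w$. Then $\|L(\zeta)\|\le C_{q,k}\|\zeta\|$, and
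$$L(\eta)^*L(\zeta)-q^kL(\zeta)L(\eta)^*=L(L(\eta)^*\zeta),\qquad [R(\eta)^*,L(\zeta)]=L(R(\eta)^*\zeta)Q_q.\tag{4}$$

The algebra $\Gamma=\Gamma_q(H,U)$ is generated by the *left fields* $s(\xi)=L(\xi)+L(\xi)^*$, $\xi\in H$. Its commutant is generated by the *right fields* $d(\eta)=R(\eta)+R(\eta)^*$, $\eta\in H'$. Reversal of tensors is a unitary exchanging $L$ and $R$. The vacuum is cyclic and separating. The modular group of the vacuum state $\varphi$ sends $s(\xi)$ to $s(\Delta^{it}\xi)$.

For $t\in[-1,1]$ there is a normal unital completely positive (u.c.p.) map $\Psi_t$ on $\Gamma$ with $\Psi_t(a)\Omega=Q_ta\Omega$.

Let $\Gamma^0$ be the unital algebra of polynomials in the left fields. Then $\Gamma^0\Omega$ is the algebraic tensor algebra of $H+iH$. We call $a\in\Gamma^0$ *homogeneous of degree $j$* if $a\Omega$ has degree $j$. In that case $a^*$ is also homogeneous of degree $j$.

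**Lemma 1.** *Let $Y=\bigoplus_{j\ge0}Y_j$. Let $\lambda:\mathcal H\to B(Y)$ be a linear map satisfying (1), with $\lambda(\xi)Y_j\subset Y_{j+1}$. Put $E=\bigcap_\xi\ker\lambda(\xi)^*$. Then*
$$(\xi_1\otimes\dots\otimes\xi_n)\otimes v\mapsto\lambda(\xi_1)\cdots\lambda(\xi_n)v$$
*defines a unitary $\mathcal F\otimes E\to Y$ carrying $L(\xi)\otimes1$ to $\lambda(\xi)$.*

*Proof.* The map is isometric by (1). The space $Y_j$ is the orthogonal sum of $E\cap Y_j$ and the closed span of the $\lambda(\xi)Y_{j-1}$. Surjectivity follows by induction on $j$. ∎

We also use three published theorems.

- **Kennedy–Nica [KN].** If $\dim\mathcal H<\infty$, the C\*-algebra generated by the $L(\xi)$ is exact. By Lemma 1 and passage to increasing unions, this holds for every $\mathcal H$.
- **Kirchberg** [BO, Theorem 9.3.1]. If $\mathcal A$ is exact and $\mathcal B$ is any C\*-algebra, the canonical map $\mathcal A^{**}\odot\mathcal B^{**}\to(\mathcal A\otimes_{\min}\mathcal B)^{**}$ is continuous for the minimal norm.
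- **Takesaki [T].** Let $\psi$ be a faithful normal state. A von Neumann subalgebra admits a $\psi$-preserving conditional expectation if and only if it is invariant under $\sigma^\psi$. In that case the modular group and modular conjugation restrict to those of the subalgebra.

Fix a free ultrafilter $\omega$ on $\mathbb N$. For a Hilbert space $X$, let $X^\omega$ be its Hilbert space ultrapower. An operator on $X$ acts termwise on $X^\omega$ and keeps its name. A map $A:X\to X^\omega$ *commutes with* $a\in B(X)$ if $Aa=aA$.

## 3. The Akemann–Ostrand obstruction

Suppose that $(H,U)$ is large and $q\neq0$. For some $c>1$, the spectral subspace of $\Delta$ for $[c^{-1},c]$ is infinite-dimensional. Both $S$ and $S^*$ preserve this subspace and are bounded on it. Its intersection with $H$ is therefore infinite-dimensional. Choose in this intersection a sequence $(\xi_n)$ that is orthonormal in $\mathcal H$, and put
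$$s_n=s(\xi_n)\in N,\qquad d_n=R(\xi_n)+R(S^*\xi_n)^*\in N'.$$
These sequences are bounded, $s_n\Omega=d_n\Omega=\xi_n$, and $S^*\xi_n\to0$ weakly. We keep this notation throughout.

The next lemma is the form in which we use the idea of [BCKW, C]. The averaging identity in its proof appears in the tracial case in [DY], and goes back to [BKS].

**Lemma 2.** *The functional $\chi(a\otimes b)=\lim_{n\to\omega}\langle\xi_n,ab\,\xi_n\rangle$ on $N\odot N'$ is unbounded for the minimal norm.*

*Proof.* By (2),
$$s_id_i=Q_q+L(\xi_i)d_i+R(\xi_i)L(\xi_i)^*+R(S^*\xi_i)^*L(\xi_i)^*.$$
By (3), $\|\sum_{i\le m}L(\xi_i)b_i\|=O(\sqrt m)$ for every bounded sequence $(b_i)$. This also holds after tensoring $L(\xi_i)$ with an identity. Hence $\frac1m\sum_{i\le m}s_id_i\to Q_q$ in norm, while $z_m=\frac1m\sum_{i\le m}s_i\otimes d_i$ tends to $0$ in the minimal norm. Thus $\chi(z_m)\to q\ne0$. ∎

**Lemma 3.** *Let $T,T':(H,U)\to(K,V)$ be intertwining isometries. Suppose that $0\ne u\in\Gamma_q(K,V)$ satisfies $u\Gamma(T)(a)=\Gamma(T')(a)u$ for all $a\in N$. Then $u$ is a scalar and $T=T'$. In particular, $N$ is a factor.*

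*Proof.* Put $f=u\Omega$. The vectors $T\xi_n$ lie in the spectral subspace for $[c^{-1},c]$, and
$$s(T'\xi_n)f=uT\xi_n=\big(R(T\xi_n)+R(S^*T\xi_n)^*\big)f.$$
So $L(T'\xi_n)f-R(T\xi_n)f\to0$. Applying $L(T'\xi_n)^*$ and using (1) and (2) gives $f-\langle T'\xi_n,T\xi_n\rangle Q_qf\to0$. Hence $f\in\mathbb C\Omega$. Thus $u$ is a scalar, and $T=T'$. ∎

In contrast to Lemma 2, the minimal norm does control vectors of infinite degree. Versions of this appear in [DY] and [I, Theorem A]. We give a short proof, using a rotation as in [DP]. From here to the end of Section 5, $q\in(-1,1)$ and $\Gamma=\Gamma_q(H,U)$ are arbitrary.

**Lemma 4.** *Let $\mathcal Z\subset\mathcal F^\omega$ be a closed subspace invariant under $\Gamma$ and $\Gamma'$, on which both act normally. If $\Pi_j\mathcal Z=0$ for all $j$, then the representation of $\Gamma\odot\Gamma'$ on $\mathcal Z$ is continuous for the minimal norm.*

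*Proof.* Let $F=\sum_i a_ib_i$ be a finite sum, with $a_i$ polynomials in the left fields and $b_i$ polynomials in the right fields. We first prove
$$\limsup_n\|F\Pi_{\ge n}\|\le\Big\|\sum a_i\otimes b_i\Big\|_{\min}.\tag{5}$$

On $\widetilde{\mathcal F}=\mathcal F_q(\mathcal H\oplus\mathcal H)$ put $\tilde L(\xi)=L(\xi\oplus0)$ and $\tilde R(\xi)=R(\xi\oplus0)$. By Lemma 1, each family is a multiple of the Fock representation. This defines representations $a\mapsto\tilde a$ and $b\mapsto\tilde b$. Put $\tilde F=\sum\tilde a_i\tilde b_i$.

Write $\widetilde{\mathcal F}=\mathcal F\otimes E$ with $\tilde L=L\otimes1$, where $E$ is the graded subspace $\bigcap\ker\tilde L(\xi)^*$. For $v\in E$, relations (1) and (2) show that $R_0(\eta)v:=\tilde R(\eta)v-\tilde L(\eta)Q_qv$ lies in $E$. Since $\tilde R$ commutes with $\tilde L$,
$$\tilde R(\eta)=1\otimes R_0(\eta)+R(\eta)\otimes Q_q|_E.\tag{6}$$

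Let $f_m$ be the projection onto the tensors with at least $m$ letters from $0\oplus\mathcal H$. It commutes with $\tilde L$ and $\tilde R$, and with both terms of (6). On its range the second term has norm $O(|q|^m)$. So for each polynomial $b$ in the right fields there is $b_0\in B(E)$ with $\|(\tilde b-1\otimes b_0)f_m\|\to0$.

Compressing to $E$ shows that we may replace $b_0$ by the compression $\kappa(b)$ of $\tilde b$ to $E$. The map $\kappa$ is u.c.p., so
$$\limsup_m\|\tilde Ff_m\|\le\Big\|\sum a_i\otimes\kappa(b_i)\Big\|\le\Big\|\sum a_i\otimes b_i\Big\|_{\min}.$$

Let $W_\varepsilon:\mathcal F\to\widetilde{\mathcal F}$ be the isometry induced by $\xi\mapsto\cos\varepsilon\,\xi\oplus\sin\varepsilon\,\xi$. Then $\|W_\varepsilon F-\tilde FW_\varepsilon\|\to0$ as $\varepsilon\to0$. In degree $n$, the operator $W_\varepsilon^*(1-f_m)W_\varepsilon$ is the scalar
$$\sum_{j<m}\binom nj\sin^{2j}\varepsilon\,\cos^{2(n-j)}\varepsilon,$$
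which tends to $0$ as $n\to\infty$ for $0<\varepsilon<\pi/2$. Therefore
$$\limsup_n\|F\Pi_{\ge n}\|\le\|W_\varepsilon F-\tilde FW_\varepsilon\|+\|\tilde Ff_m\|,$$
and (5) follows.

Let $\mathcal A$ and $\mathcal B$ be the unital C\*-algebras generated by the left and right fields. By (5), $\mathcal Z$ carries a representation of $\mathcal A\otimes_{\min}\mathcal B$. The algebra $\mathcal A$ is exact, so the induced representation of $\mathcal A^{**}\odot\mathcal B^{**}$ is min-continuous. By normality, its restriction to the direct summand $\Gamma\odot\Gamma'$ is the given representation. ∎

## 4. Escaping vectors

A *$\Gamma$-module* is a Hilbert space $X$ with a unital normal representation of $\Gamma$. Let $X^b\subset X^\omega$ be the closed span of the vectors $(a_nv)_n$, where $v\in X$ and $(a_n)$ is a bounded sequence in $\Gamma$. This subspace is invariant under $\Gamma$ and under the commutant of $\Gamma$ in $B(X)$. The commutant acts normally on it, because $b(a_nv)_n=(a_nbv)_n$.

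The space $\mathcal F^b$ is the closure of the set of vectors $(a_n\Omega)_n$. Since $Q_ta_n\Omega=\Psi_t(a_n)\Omega$, it is invariant under $Q_t$. It is therefore invariant under each $\Pi_j$, which is a continuous function of $Q_{1/2}$.

An **escaping vector of degree $k\ge1$** is a unit vector $\zeta\in\Pi_k\mathcal F^b$ such that $L(\eta)^*\zeta=R(\eta)^*\zeta=0$ for all $\eta\in\mathcal H$. Write $\zeta=(\zeta_n)$ with each $\zeta_n$ of degree $k$, and put
$$t=q^k,\qquad B:\mathcal F\to\mathcal F^\omega,\quad Bv=(L(\zeta_n)v)_n.$$
The same formula defines $B$ on every multiple $\mathcal F\otimes E$.

**Lemma 5.**

1. *$B$ is an isometry commuting with all $R(\eta)$ and $R(\eta)^*$, and $L(\eta)^*B=tBL(\eta)^*$.*
2. *$B^*aB=\Psi_t(a)$ for $a\in\Gamma^0$.*
3. *$B$ commutes with every bounded $\Gamma$-module map $\mathcal F\otimes E_1\to\mathcal F\otimes E_2$.*

*Proof.* (1) The relations follow from (4). By irreducibility $B^*B$ is a scalar, and $\|B\Omega\|=1$.

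(2) Both sides commute with the right fields, so it suffices to compare them at $\Omega$. All $L(\eta)^*$ kill $\zeta$, so normal ordering gives $a\zeta=L(a\Omega)\zeta$. Now $B^*L(\eta)=tL(\eta)B^*$ and $B^*\zeta=\Omega$ give $B^*a\zeta=Q_ta\Omega$.

(3) Taking direct sums, we may assume $E_1=E_2=E$. Put $X=\mathcal F\otimes E$. By part 1, $B$ commutes with the $*$-algebra generated by the right fields and $1\otimes B(E)$. Since $\zeta\in\mathcal F^b$, it follows that $BX\subset X^b$. This $*$-algebra is strongly dense in $\Gamma'\bar\otimes B(E)$, which acts normally on $X^b$. Kaplansky's density theorem finishes the proof. ∎

Every $\Gamma$-module $X$ is a submodule of some $\mathcal F\otimes E$. By part 3, $B$ restricts to an isometry $X\to X^\omega$. This restriction is independent of the embedding and commutes with all module maps. We call this property **naturality**.

For example, a sequence $(\eta_n)$ in $H$ that is orthonormal in $\mathcal H$ is an escaping vector of degree one. Its isometry on any module is $v\mapsto(s(\eta_n)v)_n$.

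Let $\mathcal C_j$ be the complex linear span of the maps
$$L(\eta_1)\cdots L(\eta_i)\,B\,L(\eta_{i+1})\cdots L(\eta_j):\mathcal F\to\mathcal F^\omega\qquad(0\le i\le j,\ \eta_l\in H).$$
Let $\mathcal C_j^\circ$ consist of those $C\in\mathcal C_j$ with $R(\eta)^*C\Omega=0$ for all $\eta\in\mathcal H$.

**Lemma 6.** *Each $\mathcal C_j^\circ$ is contained in $\operatorname{span}\Gamma^0B\Gamma^0$. For $a\in\Gamma^0$, the map $aB-B\Psi_t(a)$ is a finite sum of maps $Cb$ with $b\in\Gamma^0$ and $C\in\mathcal C_j^\circ$, $j\ge1$.*

*Proof.* Fix a finite-dimensional subspace $H_0\subset H$ containing all the vectors involved, and put $\mathcal H_0=H_0+iH_0$. Let $G$ be the span of the vectors $(u\otimes\zeta_n\otimes w)_n$, where $u,w$ are elementary tensors over $\mathcal H_0$. It is graded by $|u|+|w|$, with orthogonal finite-dimensional components $G_j$.

Since $\zeta$ is escaping, annihilation operators act on these vectors only by deleting letters from $u$ or $w$. Thus they preserve $G$, and $R(\eta)^*G=0$ for $\eta\perp\mathcal H_0$. Applying left fields and inducting on $|u|$ also gives $G\subset\operatorname{span}\Gamma^0B\Gamma^0\Omega$.

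Let $C\in\mathcal C_j^\circ$ and write $C\Omega=(\gamma_n)$. Then $Cw=(L(\gamma_n)w)_n$, so by (4) the map $C$ commutes with all $R(\eta)$ and $R(\eta)^*$. A bounded map commuting with the right fields is determined by its value at $\Omega$. Hence $C$ equals an element of $\operatorname{span}\Gamma^0B\Gamma^0$. Moreover $B^*C$ is a scalar and raises degrees by $j$, so $B^*C=0$ if $j\ge1$.

By the induction used in Lemma 1, $G$ is spanned by vectors $R(\eta_1)\cdots R(\eta_i)\gamma$, where $\eta_l\in\mathcal H_0$ and $\gamma\in G_j$ is killed by all $R(\eta)^*$. Each such vector equals $Cb\Omega$ for some $C\in\mathcal C_j^\circ$ and $b\in\Gamma^0$. Apply this to $aB\Omega\in G$. Since $\mathcal C_0^\circ=\mathbb CB$, we obtain
$$aB=Bb_0+\sum Cb,$$
with $j\geq1$ in every term of the sum. Multiplying by $B^*$ gives $b_0=\Psi_t(a)$. ∎

## 5. Recognizing a number operator

**Proposition 7.** *Let $X$ be a $\Gamma$-module. Let $B:X\to X^\omega$ be the isometry of an escaping vector of degree $k$, and put $t=q^k$. Let $A:X\to X^\omega$ be a bounded map commuting with $\Gamma$, and suppose that $\Phi=B^*A$ is self-adjoint.*

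(a) *We have $\Phi B=t^kB\Phi$.*

(b) *Suppose also that $q\ne0$ and $\Phi A=t^kA\Phi$. Then $(\ker\Phi)^\perp$ is a submodule of $X$. There is a unitary module isomorphism $(\ker\Phi)^\perp\cong\mathcal F\otimes E$ under which $\Phi=Q_t\otimes\Phi_0$ for some $\Phi_0\in B(E)$.*

*Proof.* By naturality we may enlarge $X$ to a multiple of $\mathcal F$, extending $A$ and $\Phi$ by zero. We claim that
$$DB=t^{k+j}BD\qquad\text{for }D=C^*A,\ C\in\mathcal C_j.\tag{7}$$

The subspace $X^f=\bigoplus_i\Pi_iX^\omega$ reduces every $L(\eta)$. By Lemma 1 it is a multiple of the Fock representation. Let $A_0$ be $A$ followed by the projection onto $X^f$. It intertwines the left fields, so it is a module map between multiples of $\mathcal F$. By Lemma 5(3),
$$\lim_{m\to\omega}\|A_0L(\zeta_m)v-L(\zeta_m)A_0v\|=0\qquad(v\in X).$$

Next, Lemma 5(1) gives $B^*L(\zeta_m)=t^kL(\zeta_m)B^*$ for each $m$. By (4), $\|L(\eta)^*L(\zeta_m)-tL(\zeta_m)L(\eta)^*\|\to0$ along $\omega$. Hence
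$$\lim_{m\to\omega}\|C^*L(\zeta_m)-t^{k+j}L(\zeta_m)C^*\|=0.$$
Since $CX\subset X^f$, we have $D=C^*A_0$. The two limits together prove (7). Taking $C=B$ proves (a).

For (b), let $\mathcal D$ be the set of operators $D=C^*A$ with $C\in\mathcal C_j^\circ$ and $j\ge1$. By Lemma 6, $D$ and $D^*$ lie in $\operatorname{span}\Gamma^0\Phi\Gamma^0$. The hypothesis then gives $D^*A=t^kAD^*$, that is, $A^*D=t^kDA^*$. Using $\Phi=A^*B$ and (7), we get $t^kD\Phi=A^*DB=t^{k+j}\Phi D$. So
$$D\Phi=t^j\Phi D.\tag{8}$$

Put $E=(\ker\Phi)^\perp\cap\bigcap_{D\in\mathcal D}\ker D$. By (8), $E$ is $\Phi$-invariant, and so $\Phi E$ is dense in $E$. Apply the second assertion of Lemma 6 to $a^*$, take adjoints, and multiply on the right by $A$. This gives
$$\Phi av=\Psi_t(a)\Phi v\qquad(a\in\Gamma^0,\ v\in E).\tag{9}$$

If $a$ is homogeneous of degree $j\ge1$ and $v,w\in E$, two applications of (9) give
$$\langle w,\Phi av\rangle=t^j\langle\Phi a^*w,v\rangle=t^{2j}\langle w,\Phi av\rangle.$$
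Thus $\langle\Phi w,av\rangle=0$, and so $aE\perp E$. It follows that $a\Omega\otimes v\mapsto av$ defines a module isometry $\mathcal F\otimes E\to X$. By (9), it carries the injective operator $Q_t\otimes\Phi|_E$ to $\Phi$.

Let $X'$ be the orthogonal complement of its range. It remains to show that $\Phi X'=0$. The space $X'$ is invariant under $\Gamma$ and $\Phi$, hence under $\mathcal D$.

Suppose that $\mu=\|\Phi|_{X'}\|>0$. Choose $\mu'$ with $|t|\mu<\mu'<\mu$, and a unit vector $v\in X'$ in the spectral subspace where $|\Phi|\ge\mu'$. Write $v=\Phi^nv_n$ with $v_n\in X'$ and $\|v_n\|\le\mu'^{-n}$. By (8),
$$\|Dv\|\le(|t|\mu/\mu')^n\|D\|\longrightarrow0\qquad(D\in\mathcal D).$$
Hence $v\in E\cap X'=0$, a contradiction. ∎

## 6. Proof of Theorem B

Write $\mathcal F=\mathcal F_r(\mathcal K)$. After reversing tensors, $M$ is generated by the right fields $d(\eta)$, $\eta\in K$. Its commutant $P$ is the $r$-Araki–Woods algebra generated by the left fields $s(\eta)$, $\eta\in K'$.

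Put $X=\mathcal F\otimes\mathbb C^\nu$. The commutant of $P$ on $X$ is $\mathcal M=\mathbb M_\nu(M)$. In this section the superscript $b$ refers to $P$. Define
$$x_n=\theta(s_n),\qquad A:X\to X^\omega,\quad Av=(x_nv)_n.$$
The map $A$ commutes with $P$. On the $N$-module $pX$ it is the isometry of the escaping vector $(\xi_n)$.

Let $\mathbb E:p\mathcal Mp\to\theta(N)$ be the given expectation. If $e\in\theta(N)'\cap p\mathcal Mp$ is a nonzero projection, then $\mathbb E(e)$ is a positive scalar, since $N$ is a factor. The map $x\mapsto\mathbb E(e)^{-1}\mathbb E(x)e$ shows that
$$\theta(N)e\subset e\mathcal Me\quad\text{is with expectation.}\tag{10}$$

### Step 1. A component of finite degree survives

The standard Hilbert space of $\mathcal M$ is $X^{\oplus\nu}$, and the commutant of $\mathcal M$ there is $\mathbb M_\nu(P)$. Let $\mathbf v=(v_1,\dots,v_\nu)$ be the vector in the positive cone that implements the state $x\mapsto\varphi(\theta^{-1}\mathbb E(pxp))$. This state has support $p$, so $\sum_i Pv_i$ is dense in $pX$.

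By Takesaki's theorem, the isometry $\iota:a\Omega\mapsto\theta(a)\mathbf v$ intertwines the modular conjugations. Thus the homomorphism
$$\theta':N'\to\mathbb M_\nu(P),\qquad\theta'(b)=J_{\mathcal M}\theta(J_NbJ_N)J_{\mathcal M},$$
satisfies $\iota\,ab=\theta(a)\theta'(b)\iota$ for $a\in N$ and $b\in N'$. In particular $x_n\mathbf v=\iota\xi_n=\theta'(d_n)\mathbf v$. The entries of $\theta'(d_n)$ are bounded sequences in $P$, so each $Av_i$ lies in $X^b$. Hence
$$AX\subset X^b.\tag{11}$$

The closed span of $\mathcal MAX$ has the form $\mathcal Z\otimes\mathbb C^\nu$, where $\mathcal Z\subset\mathcal F^b$ is invariant under $M$ and $P$. The algebra $M$ acts normally on $\mathcal Z$, because it does so on $\mathcal F^b$. The algebra $P$ also acts normally, because $a(bAv)=bA(av)$ for $a\in P$ and $b\in\mathcal M$.

Suppose that $\Pi_j\mathcal Z=0$ for all $j$. By Lemma 4, $\mathcal M\odot\mathbb M_\nu(P)$ then acts min-continuously on $(\mathcal Z\otimes\mathbb C^\nu)^{\oplus\nu}$. This space contains $(\iota\xi_n)_n$. The corresponding vector state, composed with $\theta\otimes\theta'$, is $\chi$. This contradicts Lemma 2.

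So there is a least $k$ with $\Pi_k\mathcal Z\ne0$. Since $x_n\to0$ weakly, $\mathcal Z\perp\Omega$, and hence $k\ge1$.

### Step 2. Construction of $\Phi$

For $z\in\mathcal Z$ and $\eta\in K'$, minimality of $k$ gives
$$0=\Pi_{k-1}s(\eta)z=L(\eta)^*\Pi_kz.$$
By density, $L(\eta)^*\Pi_kz=0$ for all $\eta\in\mathcal K$. The right fields give $R(\eta)^*\Pi_kz=0$ in the same way. So every unit vector of $\mathcal W=\overline{\Pi_k\mathcal Z}\subset\mathcal F^b$ is escaping.

Choose a bounded sequence $(a_n)$ in $P$ such that $\alpha=(a_n\Omega)_n$ is not orthogonal to $\mathcal W$. Taking real or imaginary parts, we may assume $a_n=a_n^*$. Rescale so that the orthogonal projection $\zeta$ of $\alpha$ onto $\mathcal W$ has norm one. Let $B:X\to X^\omega$ be the isometry of $\zeta$, and put
$$\Phi=A^*B.$$
By naturality, $B$ commutes with $\mathcal M$. If $\Phi=0$, then $BX\perp\mathcal MAX$. This would give $\zeta\perp\mathcal Z$ and hence $\zeta\perp\mathcal W$. So $\Phi\ne0$.

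We now check that $\Phi$ is self-adjoint. For $z\in\mathcal Z$, minimality of $k$ gives
$$\lim_{\varepsilon\downarrow0}\varepsilon^{-k}\langle z,Q_\varepsilon\alpha\rangle=\langle\Pi_kz,\alpha\rangle=\langle z,\zeta\rangle.$$
If $v=b\Omega\otimes h$ with $b\in M$ and $h\in\mathbb C^\nu$, then $(\Psi_\varepsilon(a_n)v)_n=bQ_\varepsilon\alpha\otimes h$ and $Bv=b\zeta\otimes h$. Consequently, for $v,w$ in the dense subspace $M\Omega\otimes\mathbb C^\nu$,
$$\langle w,\Phi v\rangle=\lim_{\varepsilon\downarrow0}\varepsilon^{-k}\lim_{n\to\omega}\langle w,x_n\Psi_\varepsilon(a_n)v\rangle.$$
Each $x_n\Psi_\varepsilon(a_n)$ is a product of commuting self-adjoint operators. So $\Phi=\Phi^*$. In particular $\Phi=p\Phi p$.

### Step 3. Two Fock structures

Apply Proposition 7(a) on $pX$ twice: once to $P$, and once to $N$ with the roles of $A$ and $B$ exchanged. We obtain
$$\Phi B=r^{k^2}B\Phi,\qquad\Phi A=qA\Phi.$$
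Computing $A^*\Phi B$ in two ways gives $r^{k^2}\Phi^2=q\Phi^2$. Since $\Phi^2\neq0$,
$$q=r^{k^2}.$$

Proposition 7(b) now applies to both algebras. Put $Y=(\ker\Phi)^\perp$ and $t=r^k$. The space $Y$ is invariant under $\theta(N)$ and $P$. It carries two multiples of Fock representations: $\lambda:\mathcal H\to B(Y)$ with parameter $q$, and $\rho:\mathcal K\to B(Y)$ with parameter $r$. On $Y$ they satisfy
$$\theta(s(\xi))=\lambda(\xi)+\lambda(\xi)^*\quad(\xi\in H),\qquad s(\eta)=\rho(\eta)+\rho(\eta)^*\quad(\eta\in K'),$$
$$\Phi\lambda(\xi)=q\lambda(\xi)\Phi,\qquad\Phi\rho(\eta)=t\rho(\eta)\Phi.$$
From now on, identify $Y$ with $\mathcal F\otimes E$ so that $\rho=L\otimes1$. By naturality, $Av=(\lambda(\xi_n)v)_n$ and $Bv=(\rho(\zeta_n)v)_n$ for $v\in Y$.

Say that $F\in B(Y)$ has *weight* $\mu$ if $\Phi F=\mu F\Phi$. If finitely many operators $F_i$ of distinct weights $\mu_i$ sum to zero, then each of them is zero. Indeed, $\sum_i\mu_i^nF_i\Phi^n=0$ for all $n$, and $\Phi^n$ has dense range in $Y$, so the Vandermonde determinant applies.

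For $\xi\in H$ and $\eta\in K'$, commutation of $\theta(N)$ with $P$ reads
$$[\lambda(\xi),\rho(\eta)]+[\lambda(\xi),\rho(\eta)^*]+[\lambda(\xi)^*,\rho(\eta)]+[\lambda(\xi)^*,\rho(\eta)^*]=0.\tag{12}$$
The four terms have weights $qt$, $q/t$, $t/q$ and $1/(qt)$.

If $k\ge2$, then $|q|<|t|<1$ and these weights are distinct. By density, $\lambda(\xi)^*$ then commutes with $\rho(\eta)$ for all $\eta\in\mathcal K$. Taking weak limits along $\omega$,
$$\Phi|_Y=\lim_n\lambda(\xi_n)^*\rho(\zeta_n)=\lim_n\rho(\zeta_n)\lambda(\xi_n)^*=0,$$
a contradiction. Therefore **$k=1$ and $r=q$**.

### Step 4. Comparing the two structures

Put $Z(\eta,\xi)=[\rho(\eta)^*,\lambda(\xi)]$ for $\eta\in\mathcal K$ and $\xi\in\mathcal H$. Separating weights in (12) shows that all $\lambda(\xi)$ commute with all $\rho(\eta)$, and that
$$Z(\eta,\xi)=[\lambda(\xi)^*,\rho(\eta)]=Z(\eta,\xi)^*\qquad(\xi\in H,\ \eta\in K').\tag{13}$$
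Hence the norm-closed span $\mathcal S$ of all the $Z(\eta,\xi)$ is closed under adjoints.

Take the commutator of relation (1) for $\rho$ with $\lambda(\xi)$, and the commutator of relation (1) for $\lambda$ with $\rho(\eta)$. Using (13), we obtain
$$Z\rho(\eta)=q\rho(\eta)Z,\qquad Z\lambda(\xi)=q\lambda(\xi)Z\qquad(Z\in\mathcal S,\ \eta\in\mathcal K,\ \xi\in\mathcal H).\tag{14}$$
Taking adjoints gives $\rho(\eta)^*Z=qZ\rho(\eta)^*$. So each $Z\in\mathcal S$ commutes with $\rho(\eta)^*\lambda(\xi)$ and with $\lambda(\xi)\rho(\eta)^*$. In particular, the elements of $\mathcal S$ commute with each other. They also preserve $\Omega\otimes E=\bigcap\ker\rho(\eta)^*$. By (14),
$$Z(\eta,\xi)=Q_q\otimes z(\eta,\xi),$$
where the operators $z(\eta,\xi)$ generate an abelian von Neumann algebra $\mathcal A\subset B(E)$.

For $w\in E$ we have $\rho(\eta)^*\lambda(\xi)(\Omega\otimes w)=\Omega\otimes z(\eta,\xi)w$. The components of $\lambda(\xi)(\Omega\otimes w)$ of degree at least two are therefore killed by all $\rho(\eta)^*$, and so they vanish. If $(e_i)$ is an orthonormal basis of $\mathcal K$, it follows that
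$$\lambda(\xi)(\Omega\otimes w)=\Omega\otimes\lambda_0(\xi)w+\sum_ie_i\otimes z(e_i,\xi)w\tag{15}$$
for some $\lambda_0(\xi)\in B(E)$.

We claim that $\lambda_0=0$. Let $e$ be the projection of $X$ onto $Y$. It commutes with $P$ and $\theta(N)$, so (11) gives $AY\subset Y^b$.

For any $(y_n)\in Y^b$, the sequence $(\Pi_0\otimes1)y_n$ converges in norm along $\omega$. This is clear when $y_n=c_nf\otimes w$ with $(c_n)$ bounded in $P$, and it passes to the closed span. Since $\lambda(\xi_n)\to0$ weakly, we conclude that $\|\lambda_0(\xi_n)w\|\to0$ along $\omega$.

The map $A$ is isometric on $Y$. By (15), the uniformly bounded operators
$$g_n=\sum_iz(e_i,\xi_n)^*z(e_i,\xi_n)$$
therefore converge weakly to $1$ along $\omega$. By (14),
$$(Q_{q^2}\otimes g_n)\lambda(\xi)=q^2\lambda(\xi)(Q_{q^2}\otimes g_n).$$
Pass to the limit and compress to $\Omega\otimes E$. This gives $\lambda_0(\xi)=q^2\lambda_0(\xi)$, which proves the claim.

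Since $\lambda$ commutes with $\rho$, we now have, for all finite tensors $f$,
$$\lambda(\xi)(f\otimes w)=\sum_iR(e_i)f\otimes z(e_i,\xi)w.\tag{16}$$

### Step 5. Extracting one summand

By (16), $1\otimes\mathcal A'$ commutes with $\theta(N)$ and $P$ on $Y$. Conversely, let $F\in B(Y)$ commute with both algebras. By naturality, $F$ and $F^*$ commute with $A$ and $B$, so $F$ commutes with $\Phi$. Separating weights shows that $F$ commutes with all $\lambda(\xi)$, $\rho(\eta)$ and their adjoints. Thus $F\in1\otimes\mathcal A'$.

So $1\otimes\mathcal A'$ is the relative commutant of $\theta(N)e$ in $e\mathcal Me=M\bar\otimes B(E)$. By (10), some faithful normal state has a modular group preserving $\theta(N)e$, and hence preserving this relative commutant. Takesaki's theorem gives a normal expectation onto $1\otimes\mathcal A'$, which restricts to a normal expectation $B(E)\to\mathcal A'$.

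Compose this expectation with a normal state on $\mathcal A'$. Since $\mathcal A$ is the center of $\mathcal A'$, the density matrix of the resulting state commutes with $\mathcal A$. It has a nonzero finite-dimensional eigenspace, so $\mathcal A$ has a joint unit eigenvector $w$.

Define $T:\mathcal H\to\mathcal K$ by $z(\eta,\xi)w=\langle\eta,T\xi\rangle w$. By (16), the subspace $\mathcal F\otimes w$ reduces $\lambda(\xi)$, which acts on it as $R(T\xi)$. Relation (1) shows that $T$ is an isometry. By (13), $TH\subset K''=K$.

The inclusion $\mathcal F\cong\mathcal F\otimes w\subset X$ commutes with $P$. It is therefore an isometry $u\in\mathbb M_{\nu,1}(M)$. We have $uu^*\le p$ and
$$\theta(a)u=u\pi(a)\qquad(a\in N),$$
where $\pi:N\to M$ is a unital normal embedding with $\pi(s(\xi))=d(T\xi)$.

### Step 6. $T$ intertwines the representations

By (10), applied to $uu^*$, there is a faithful normal expectation $\mathbb E_0:M\to\pi(N)$. Put $\psi=\varphi\circ\pi^{-1}\circ\mathbb E_0$.

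Let $b$ be a polynomial in the generators of $M$, and put $a=\pi^{-1}\mathbb E_0(b)$. Lemma 5(2), applied to $M$ and the escaping vector $(T\xi_n)$, shows that $\pi(s_n)b\pi(s_n)\to\Psi_q(b)$ weakly along $\omega$. Also $d_n^*d_n\Omega=\Omega+\xi_n\otimes S^*\xi_n\to\Omega$ weakly. Hence
$$\psi(\Psi_q(b))=\lim_{n\to\omega}\varphi(s_nas_n)=\lim_{n\to\omega}\langle d_n^*d_n\Omega,a\Omega\rangle=\varphi(a)=\psi(b).$$
So $\psi$ vanishes on homogeneous polynomials of positive degree, and $\psi$ is the vacuum state of $M$. By Takesaki's theorem, $\pi$ intertwines the two vacuum modular groups. Thus $T$ intertwines $U$ and $V$, and $\pi=\Gamma(T)$.

### Step 7. Exhaustion and uniqueness

Take a maximal family of such pairs $(u_i,T_i)$ with mutually orthogonal projections $u_iu_i^*\le p$. It is at most countable, because $X$ is separable. The projection $p'=p-\sum_i u_iu_i^*$ commutes with $\theta(N)$. If $p'\neq0$, then by (10) we could apply Steps 1–6 to $\theta(\cdot)p'$, contradicting maximality. This proves the formula for $\theta$.

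Let $(u_j',T_j')$ be a second decomposition. By Lemma 3, each $u_j'^*u_i$ is a scalar, and it vanishes unless $T_j'=T_i$. These scalars form a unitary matrix. So every isometry occurs equally often in the two families. ∎

## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Equivalent representations give isomorphic algebras, by second quantization. Conversely, apply Theorem B to an isomorphism $\theta:N\to M$. Then $q=r$, and the projections $u_iu_i^*$ are central in the factor $M$. So there is exactly one summand, and $\theta=\operatorname{Ad}u\circ\Gamma(T)$ with $u$ unitary.

Since $\Gamma(T)$ is onto, $T\mathcal H=\mathcal K$. The $V$-invariant subspace $TH$ and its real orthogonal complement in $K$ are orthogonal in $\mathcal K$. Therefore $TH=K$. Finally, $T$ is unique by Lemma 3. ∎

*Proof of Corollary C.* (1) Write $\Gamma_r(K)^t=p\mathbb M_\nu(\Gamma_r(K))p$ with $(\operatorname{Tr}\otimes\tau)(p)=t$. A unital embedding between $\mathrm{II}_1$ factors is normal and with expectation, so Theorem B applies. It gives $r=q$ and an isometry $\ell^2\to K$. Each $u_iu_i^*$ has trace one, so $t=|I|\in\mathbb N$. For the converse, use a diagonal embedding.

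(2) If $N\cong N^t$, then both $t$ and $1/t$ are integers by part 1. Hence $t=1$. The description of $\operatorname{Out}(N)$ is a case of Theorem A.

(3) Let $N_0\subset N$ have finite index $t$. The $N$-bimodule $L^2(\langle N,e_{N_0}\rangle)$ has right dimension $t$. Its left action embeds $N$ unitally in $N^t$, so $t\in\mathbb N$. Conversely, a cyclic subgroup of order $n$ in $O(\ell^2)$ acts outerly on $N$, and its fixed-point subfactor has index $n$. ∎
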